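\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\eps{\varepsilon}
\newcommand\G{\mathcal{G}}
\newcommand\Lat{\mathcal{L}}
\newcommand\M{\mathcal{M}}
\newcommand\Nb{\mathcal{N}}
\newcommand\Fam{\mathcal{F}}
\newcommand\Pf{\mathcal{P}}
\newcommand\Hn{\mathcal{H}^{n-1}}
\newcommand\SO{\mathrm{SO}(n)}
\newcommand\BV{\mathrm{BV}}
\newcommand\PC{\mathrm{SBV}_0}
\newcommand\dG{\mathrm{d}_{\G}}
\newcommand\Id{\mathrm{Id}}
\newcommand\di{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Curl}{Curl}
\DeclareMathOperator{\Per}{Per}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[The Read--Shockley law in three and higher dimensions]{The Read--Shockley law for grain boundaries in three and higher dimensions}
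\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We derive the grain-boundary energy of a polycrystal from a geometrically nonlinear model of dislocations, in every dimension $n\ge2$. The dislocations are not assumed to be dilute, straight or well separated, and the deformation is defined only modulo the translations and rotations of the lattice. As the lattice spacing tends to zero, the energies $\Gamma$-converge to an interfacial energy on piecewise constant orientation fields. For small misorientation $\theta$ its density is of order $\theta|\log\theta|$, uniformly in the rotation axis and in the normal. This is the Read--Shockley scaling law, previously derived in the plane.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We study how grain boundaries arise from the elastic energy of dislocations. Two crystals whose orientations differ by a small angle $\theta$ can be joined by an array of dislocations with spacing $\eps/\theta$, where $\eps$ is the lattice parameter. Read and Shockley \cite{RS} computed that such an array has an energy of order $\eps\theta|\log\theta|$ per unit area. Their computation gives an upper bound. To derive the law one must also show that no other arrangement of defects is cheaper, and that configurations of this energy organize into grains at all.

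In the plane this was achieved by Lauteri and Luckhaus \cite{LL1}, for an energy which adds the area of the dislocation cores to a nonlinear elastic term. Fortuna, Garroni and Spadaro \cite{FGS} then proved $\Gamma$-convergence of the planar model to a sharp-interface energy. For linearized planar polycrystals see \cite{FPP}. The lower bounds in these works use that dislocations are points, which can be grouped by ball constructions.

In three dimensions dislocations are lines, which may branch, tangle, or form loops at all scales. Rigidity estimates for incompatible fields are available \cite{LL2,CG}, extending the planar one of \cite{MSZ}, but they do not see the logarithm. The logarithmic line tension has been derived under diluteness assumptions on the lines \cite{CGO,GMS}, and these exclude grain boundaries. To our knowledge, both the Read--Shockley lower bound and the emergence of grains have remained open for $n\ge3$.

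The purpose of this paper is to prove both, together with the full $\Gamma$-convergence result. We take our treatment of the point group from Conti, Crismale, Garroni and Malusa \cite{CCGM}. They start from sharp-interface energies with Read--Shockley growth and construct a phase-field approximation whose order parameter lives in the quotient by the point group. They return to single-valued fields by inverting the quotient map on small balls and cutting along level sets chosen with the coarea formula (see also \cite{DI,CO}). We consider the deformation itself modulo the whole symmetry group of the lattice. Dislocations are then the obstructions to lifting, and they can be counted without any description of their geometry.

\subsection{Formulation of the main results}
Let $n\ge2$ and let $\Omega\subset\R^n$ be a bounded open set with Lipschitz boundary. We fix a Bravais lattice $\Lat\subset\R^n$ and a finite group $\G\subset\SO$, possibly trivial, with $G\Lat=\Lat$ for all $G\in\G$. We set
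\[
\Gamma_\eps:=\{z\mapsto Gz+\eps b\colon G\in\G,\ b\in\Lat\},\qquad
\dG(F,F'):=\min_{G\in\G}|GF-F'|\quad\text{for }F,F'\in\R^{n\times n}.
\]
A \emph{$\Gamma_\eps$-deformation} $y$ on an open set $U$ is given by an open cover $(U_a)$ of $U$ and by maps $y_a\in H^1_{\rm loc}(U_a;\R^n)$ with $y_a=\gamma_{ab}y_b$ on $U_a\cap U_b$. The transitions $\gamma_{ab}\in\Gamma_\eps$ are locally constant and satisfy $\gamma_{ab}\gamma_{bc}=\gamma_{ac}$. Thus $y$ has a single-valued \emph{branch} on every convex open subset of $U$, unique up to an element of $\Gamma_\eps$. The strain $\beta:=\nabla y$ is defined up to left multiplication by $\G$.

We write $X_r:=\{x\colon\dist(x,X)\le r\}$. An \emph{$\eps$-configuration} in $\Omega$ is a pair $(y,S)$, where $S\subset\R^n$ is an arbitrary closed set and $y$ is a $\Gamma_\eps$-deformation on $\Omega\setminus S_\eps$. On the \emph{core} $S_\eps$ we put $\beta:=\Id$. The energy in $A\subset\Omega$ is
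\begin{equation}\label{eq:energy}
E_\eps(y,S;A):=\int_{A\setminus S_\eps}W(\beta)\di x+|S_\eps\cap A|,\qquad F_\eps:=\frac1\eps E_\eps .
\end{equation}
Here $W$ is continuous, $W(GFO)=W(F)$ for $G\in\G$ and $O\in\SO$, and
\[
c\dist^2(F,\SO)\le W(F)\le C\dist^2(F,\SO).
\]
If $\G=\{\Id\}$, admissibility means that outside the core $\beta$ is curl-free and has circulations in $\eps\Lat$. For $n=2$ this is the model of \cite{LL1,FGS}, up to normalizations and minor differences in the admissible class. If $\G$ is not trivial, disclinations are allowed as well.

We denote by $\PC(\Omega;\SO/\G)$ the $\BV$ maps with values in the compact manifold $\SO/\G$ whose derivative is concentrated on the jump set. We write $\beta_\eps\to u$ if $\int_\Omega\dG(\beta_\eps,u)\di x\to0$. The limit functional is
\[
F(u):=\int_{J_u}\psi(u^-,u^+,\nu_u)\di\Hn,\qquad u\in\PC(\Omega;\SO/\G),
\]
where $\psi$ is given by the cell formula \eqref{eq:psi}. Finally, let
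\[
\varrho(t):=t\log(2+1/t),\qquad\varrho(0):=0 .
\]

\begin{theorem}\label{thm:main}
Along every sequence $\eps\to0$ we have the following.
\begin{itemize}
\item[(C)] If $\sup_\eps F_\eps(y_\eps,S^\eps;\Omega)<\infty$, then a subsequence satisfies $\beta_\eps\to u$ for some $u\in\PC(\Omega;\SO/\G)$.
\item[(LB)] If $\beta_\eps\to u\in\PC(\Omega;\SO/\G)$, then $F(u)\le\liminf_\eps F_\eps(y_\eps,S^\eps;\Omega)$.
\item[(UB)] For every $u\in\PC(\Omega;\SO/\G)$ there are $\eps$-configurations with $\beta_\eps\to u$ and $\limsup_\eps F_\eps(y_\eps,S^\eps;\Omega)\le F(u)$.
\item[(RS)] The density $\psi$ is continuous. There are $c,C>0$, depending only on $n,\Lat,\G,W$, such that for all $R^\pm\in\SO$ and all unit vectors $\nu$
\begin{equation}\label{eq:RS}
c\,\varrho(\theta)\le\psi(R^-,R^+,\nu)\le C\varrho(\theta),\qquad\theta:=\dG(R^-,R^+).
\end{equation}
\end{itemize}
\end{theorem}

By the lifting theorem \cite[Theorem 2.12]{CCGM}, each limit $u$ is represented by a piecewise constant field of rotations. Hence $F$ is an energy of the type taken as a starting point in that paper. We do not identify the exact prefactor of $\theta|\log\theta|$.

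\subsection{Application to bicrystals}
Theorem~\ref{thm:main} gives the optimal energy scaling under a prescribed misorientation, for tilt, twist and mixed boundaries alike. Let $\Omega=\omega\times(-1,1)$, with $\omega\subset\R^{n-1}$ bounded, open and Lipschitz. Let $m_\eps$ be the infimum of $E_\eps(\cdot\,;\Omega)$ over the configurations which, in $\Omega\cap\{\pm x_n>1/2\}$, have no core and satisfy $\beta=R^\pm$ modulo $\G$.

\begin{corollary}\label{cor:bi}
With $\theta:=\dG(R^-,R^+)$,
\[
c\,\varrho(\theta)\Hn(\omega)\le\liminf_{\eps\to0}\frac{m_\eps}\eps\le\limsup_{\eps\to0}\frac{m_\eps}\eps\le C\varrho(\theta)\Hn(\omega).
\]
\end{corollary}

\subsection{Main difficulties and novelties}
One cannot reduce to the planar case by slicing. The restriction of $y$ to a plane is a membrane, which can bend at no cost, so that rigidity is lost. Moreover, a cloud of small loops can imitate any small plastic strain, and there need not be any defect-free region of mesoscopic size.

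We therefore do not follow the dislocation lines. We call a dyadic cube of side $\ell$ \emph{defective} if the strain deviates in it from every rotation by a fixed fraction of $\eps/\ell$. This is the deviation produced by a single dislocation crossing the cube. The central estimate, Proposition~\ref{prop:count}, reads
\begin{equation}\label{eq:intro}
\sum_{Q\text{ defective}}\ell_Q^{\,n-2}\le C\eps^{-2}E_\eps ,
\end{equation}
where the sum runs over \emph{all} scales. It has two ingredients. On a cube which is not defective, $y$ can be lifted to a single-valued map after a modification near smaller defective cubes (Lemma~\ref{lem:lift}). The resulting recursion between scales is contractive, by a discrete Sobolev inequality with an exponent below one (Lemma~\ref{lem:sob}). Counting cubes above a scale-dependent threshold is reminiscent of the wavelet estimates for $\BV$ functions in \cite{CDDD}.

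From \eqref{eq:intro} we construct a $\BV$ orientation field close to $\beta$. Cutting along its level sets shows that each of about $|\log\theta|$ scales must carry the full Burgers vector of the interface (Proposition~\ref{prop:log}). This gives the logarithm, and it also excludes diffuse gradients in the limit.

Section~\ref{sec:setting} introduces the order parameter and proves the lifting lemma. Compactness is established in Section~\ref{sec:comp}. Section~\ref{sec:psi} deals with the density $\psi$, and Section~\ref{sec:gamma} completes the proofs.

\section{Formulation with an order parameter valued in the quotient}\label{sec:setting}

\subsection{Notation}
Unless stated otherwise, constants $c,C>0$ depend only on $n,\Lat,\G,W$. We fix a basis $b_1,\dots,b_n$ of $\Lat$, with dual basis $b_k^*$, and a standard mollifier $\phi$ supported in $B_1$. We also fix exponents
\[
1<q<\frac n{n-1},\qquad p:=\frac{n-1}n,\qquad\kappa:=1-pq>0 ,
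\]
and note that $q<2$. Dyadic cubes are half-open, $\ell_Q$ is the side of $Q$, and $\lambda Q$ is the concentric dilate. The function $\varrho$ is increasing and $\varrho(t)/t$ is decreasing. For a matrix field $T$ we set $(\Curl T)_{ikl}:=\partial_kT_{il}-\partial_lT_{ik}$. For standard facts on $\BV$ functions we refer to \cite{AFP}.

We use the rigidity estimate of Friesecke, James and M\"uller \cite{FJM}; see \cite{CS} for exponents other than $2$. If $X$ is a ball or a cube, $\alpha\in\{q,2\}$ and $y\in W^{1,\alpha}(X;\R^n)$, then
\begin{equation}\label{eq:FJM}
\min_{R\in\SO}\int_X|\nabla y-R|^\alpha\di x\le C\int_X\dist^\alpha(\nabla y,\SO)\di x .
\end{equation}

As in \cite{CCGM}, let $r_0:=\frac14\min\{|G-\Id|\colon G\in\G,\ G\neq\Id\}$, with $r_0:=1$ if $\G$ is trivial. For every $R\in\SO$ the triangle inequality gives
\begin{equation}\label{eq:r0}
|GF-F'|\ge2r_0\ge|F-F'|\qquad\text{for }F,F'\in\overline B_{r_0}(R),\ G\in\G\setminus\{\Id\}.
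\end{equation}
Hence the quotient map is an isometry on $\overline B_{r_0}(R)$.

The group $\G$ acts freely on $\mathrm{GL}^+(n)$, so the quotient is a smooth manifold. We embed it in some $\R^{N-1}$ and append a last coordinate equal to $1$. This defines a smooth $\G$-invariant map $j\colon\mathrm{GL}^+(n)\to\R^N$. On the compact set $\Nb:=\{F\colon\dist(F,\SO)\le1/2\}$ it satisfies
\[
c\,\dG(F,F')\le|j(F)-j(F')|\le C\dG(F,F').
\]
We identify $\SO/\G$ with $\M:=j(\SO)$.

\subsection{Functional setting: the regularized order parameter}
We first replace a configuration by a Lipschitz field which is defined also in the core. Let $\Omega^\eps:=\{x\in\Omega\colon\dist(x,\partial\Omega)>4\eps\}$.

\begin{lemma}\label{lem:reg}
Let $(y,S)$ be an $\eps$-configuration of finite energy. There are a $1/\eps$-Lipschitz function $v\colon\Omega^\eps\to[0,1]$ and a smooth $\Gamma_\eps$-deformation $\hat y$ on $\{v>0\}$, with $\hat\beta:=\nabla\hat y\in\Nb$, for which the following holds. The functions
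\[
w:=v\,j(\hat\beta)\quad(w:=0\text{ where }v=0),\qquad e:=\dist(w,\M)
\]
satisfy $|w|+\eps|\nabla w|\le C$, and for every open $U\subset\Omega^\eps$
\begin{equation}\label{eq:reg}
\int_Ue^2\di x+|U\cap\{v<1\}|+\int_{U\cap\{v=1\}}\dG^2(\beta,\hat\beta)\di x\le CE_\eps(y,S;U_{4\eps}\cap\Omega).
\end{equation}
\end{lemma}

\begin{proof}
At the points of $\Omega$ with $\dist(x,S)>2\eps$ and $\dist(x,\partial\Omega)>\eps$ we set $\hat y:=y*\phi_\eps$, branch by branch. This is consistent because $\Gamma_\eps$ acts by affine maps. Let $f(x)^2:=\fint_{B_\eps(x)}\dist^2(\beta,\SO)$. By \eqref{eq:FJM},
\[
\dist(\hat\beta,\SO)+\eps|\nabla\hat\beta|\le C_0f .
\]
Let $Z:=S_{2\eps}\cup\{C_0f\ge1/2\}$ and $v:=1\wedge\dist(\cdot,Z)/\eps$. The bounds on $w$ and $\nabla w$ follow.

If $v(x)<1$, then $E_\eps(y,S;B_{4\eps}(x))\ge c\eps^n$. If $v(x)=1$, then $e(x)\le Cf(x)$. So the first two terms in \eqref{eq:reg} are estimated by Fubini's theorem. If $v(x)=1$, the ball $B_{2\eps}(x)$ misses the core, and \eqref{eq:FJM} gives $\int_{B_\eps(x)}\dG^2(\beta,\hat\beta)\le CE_\eps(y,S;B_{2\eps}(x))$. A cover with bounded overlap yields the third estimate.
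\end{proof}

The last coordinate of $w$ is $v$. Therefore, for every $R\in\SO$,
\begin{equation}\label{eq:comp}
1-v\le|w-j(R)|,\qquad c\,\dG(\hat\beta,R)\le|w-j(R)|\le C\big(\dG(\hat\beta,R)+1-v\big)\quad\text{on }\{v>0\}.
\end{equation}
In particular $1-v\le e$, and $\dist(\hat\beta,\SO)\le Ce$ on $\{v>0\}$.

Along a sequence with $F_\eps$ bounded we have $E_\eps\to0$, so $|\beta_\eps|^2$ is equi-integrable. By \eqref{eq:reg}, for $u\colon\Omega\to\M$ the following are then equivalent: $\beta_\eps\to u$; $w_\eps\to u$ in $L^1_{\rm loc}(\Omega)$; $\dG(\beta_\eps,u)\to0$ in $L^2(\Omega)$.

\subsection{Lifting on cubes of small oscillation}
For $X\subset\Omega^\eps$, and for a dyadic cube $Q$ with $5Q\subset\Omega^\eps$, we set
\[
I(X):=\min_{z\in\M}\int_X|w-z|^q\di x,\qquad a(Q):=\frac{I(5Q)}{\eps^q\ell_Q^{\,n-q}},
\]
and we denote by $z_Q\in\M$ a minimizer for $I(5Q)$. The cube $Q$ is \emph{defective} if $a(Q)>\eta$, where $\eta$ is the constant fixed in the next lemma. Since $w$ is bounded, defective cubes have side at least $c\eps$.

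\begin{lemma}\label{lem:lift}
If $\eta>0$ is small enough, the following holds. Let $Q$ be a dyadic cube of side $\ell\ge\eps$, with $5Q\subset\Omega^\eps$, which is not defective. Let $R\in\SO$ satisfy $j(R)=z_Q$. Then there are a Lipschitz map $\tilde y\colon3Q\to\R^n$, a set $O\subset3Q$, and a family $\Pf(Q)$ of defective cubes $P$ with $5P\subset5Q$, such that:
\begin{itemize}
\item[i)] almost everywhere in $3Q\setminus O$ we have $v\ge\frac12$, $\nabla\tilde y\in\Nb$, $|\nabla\tilde y-R|\le r_0/2$ and $w=v\,j(\nabla\tilde y)$;
\item[ii)] $\displaystyle\int_O\big(|w-z_Q|^\alpha+|\nabla\tilde y-R|^\alpha\big)\di x\le C\eps^\alpha\sum_{P\in\Pf(Q)}\ell_P^{\,n-\alpha}$ for $\alpha\in\{1,q\}$;
\item[iii)] $\displaystyle I(3Q)\le C\int_{3Q}e^q\di x+C\sum_{P\in\Pf(Q)}I(5P)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $h:=|w-z_Q|$, so that $|\nabla h|\le C/\eps$.

\emph{Step 1. Removing the point group.}
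By \eqref{eq:comp} there is $r_1>0$ such that $h<3r_1$ implies $v>1/2$ and $\dG(\hat\beta,R)<r_0/2$. On the open set $\{h<3r_1\}$ we consider the local branches of $\hat y$ with $|\nabla\hat y-R|<r_0/2$. By \eqref{eq:r0} they differ only by translations in $\eps\Lat$, and they satisfy $|\nabla\hat y-R|=\dG(\hat\beta,R)\le Ch$.

Let $\chi\colon\R\to[0,1]$ be Lipschitz, equal to $1$ on $[0,r_1]$ and to $0$ on $[2r_1,\infty)$. The functions
\[
\Phi_k(x):=\chi(h(x))\exp\big(2\pi i\,b_k^*\cdot(\hat y(x)-Rx)/\eps\big),\qquad k=1,\dots,n,
\]
are single-valued and Lipschitz on $5Q$. Moreover
\begin{equation}\label{eq:Phi}
|\nabla\Phi_k|\le Ch/\eps,\qquad|\Phi_k|=1\text{ on }\{h\le r_1\}.
\end{equation}

\emph{Step 2. Heavy balls.}
Let $\delta>0$ be a small constant, which is chosen before $\eta$. For $x\in4Q$ and $0<t\le\ell/2$ we call $B_t(x)$ \emph{heavy} if
\[
\fint_{B_t(x)}h^q\ge(\delta\eps/t)^q .
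\]
Since $\int_{5Q}h^q\le\eta\eps^q\ell^{n-q}$, for $\eta$ small all heavy balls have radius at most $\ell/100$. If $x$ is the center of a heavy ball, let $t(x)$ be the largest heavy radius.

The bound on $\nabla h$ provides $t_0=c\eps\le\eps/2$ such that $h\ge r_1/2$ on $B_{t_0}(x)$ whenever $h(x)\ge r_1$. For $\delta$ small this ball is heavy, so that
\begin{equation}\label{eq:t0}
t(x)\ge t_0\qquad\text{for all }x\in4Q\text{ with }h(x)\ge r_1 .
\end{equation}
By Vitali's lemma there are disjoint balls $B_{t_i}(x_i)$, with $t_i=t(x_i)$, such that
\[
O':=\bigcup_xB_{4t(x)}(x)\subset\bigcup_iB_{11t_i}(x_i).
\]
The balls on the right are not heavy. Hence
\begin{equation}\label{eq:O}
\int_{O'}h^\alpha\di x\le C\eps^\alpha\sum_it_i^{\,n-\alpha},\qquad\alpha\in\{1,q\}.
\end{equation}

Let $P_i\ni x_i$ be the dyadic cube with $t_i\le\ell_{P_i}<2t_i$. Then $B_{2t_i}(x_i)\subset5P_i\subset5Q$. We claim that $P_i$ is defective. For $z\in\M$ let $A^q:=\fint_{B_{2t_i}(x_i)}|w-z|^q$. Since $B_{t_i}(x_i)$ is heavy and $B_{2t_i}(x_i)$ is not,
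\[
\frac{\delta\eps}{t_i}\le|z-z_Q|+2^{n/q}A,\qquad|z-z_Q|\le\frac{\delta\eps}{2t_i}+A .
\]
So $A\ge c\delta\eps/t_i$, and $a(P_i)\ge c\delta^q>\eta$ if $\eta$ is small. We let $\Pf(Q)$ be the set of the cubes $P_i$. Each of them arises from a bounded number of indices $i$, because the balls are disjoint.

\emph{Step 3. Removing the translations.}
We average at a variable radius, as in \cite{SU}. Let
\[
\rho(x):=\sup_{x'}\Big(2t(x')-\tfrac12|x-x'|\Big)_+,\qquad
\Psi_k(x):=\fint_{B_1}\Phi_k(x+\rho(x)\xi)\di\xi\quad\text{for }x\in3Q,
\]
with $\rho:=0$ if there is no heavy ball. The function $\rho$ is $\frac12$-Lipschitz, $\rho\le\ell/50$, and $\{\rho>0\}=O'$. Put $O:=O'\cap3Q$. In $3Q\setminus O$ we have $\Psi_k=\Phi_k$, and $h<r_1$ by \eqref{eq:t0}.

Let $x\in O$. The ball $B:=B_{\rho(x)}(x)\subset4Q$ is not heavy, since otherwise $t(x)\ge\rho(x)\ge2t(x)$. By \eqref{eq:Phi} and Poincar\'e's inequality,
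\[
1-|\Psi_k(x)|\le\fint_B|\Phi_k-\Psi_k(x)|+\fint_B(1-|\Phi_k|)\le C\delta+\frac{|B\cap\{h>r_1\}|}{|B|}.
\]
If $\rho(x)\ge t_0$, the last term is at most $\delta\eps/(t_0r_1)\le C\delta$. If $\rho(x)<t_0$, it vanishes by \eqref{eq:t0} and the definition of $\rho$. We fix $\delta$ so small that $|\Psi_k|\ge1/2$ on $3Q$.

A Lipschitz function on a cube which stays away from zero has a Lipschitz phase. We write $\Psi_k=|\Psi_k|\exp(2\pi i\vartheta_k/\eps)$ and define
\[
\tilde y(x):=Rx+\sum_k\vartheta_k(x)b_k .
\]

\emph{Step 4. Conclusion.}
Almost everywhere in $3Q\setminus O$ we have $\nabla\Psi_k=\nabla\Phi_k$. There $\nabla\tilde y$ is thus the gradient of the branches chosen in Step 1, and i) holds.

In $O$, \eqref{eq:Phi} gives $|\nabla\tilde y(x)-R|\le C\fint_{B_1}h(x+\rho(x)\xi)\di\xi$. For $|\xi|\le1$ the map $x\mapsto x+\rho(x)\xi$ is injective, has Jacobian at least $1/2$, and sends $O'$ into $O'$. So ii) follows from Jensen's inequality and \eqref{eq:O}.

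By i), ii) and \eqref{eq:FJM}, there is $R'\in\SO$ with
\[
\int_{3Q}|\nabla\tilde y-R'|^q\di x\le C\int_{3Q}e^q\di x+C\eps^q\sum_{P\in\Pf(Q)}\ell_P^{\,n-q}.
\]
Outside $O$ we have $|w-j(R')|\le C(|\nabla\tilde y-R'|+e)$. In $O$ we have $|w-j(R')|\le h+C|R-\nabla\tilde y|+C|\nabla\tilde y-R'|$. Since $\eta\eps^q\ell_P^{\,n-q}\le I(5P)$ for defective $P$, we obtain iii).
\end{proof}

\section{Compactness}\label{sec:comp}

We begin with the inequality which links different scales. It is essential that its constant does not depend on the number of subcubes.

\begin{lemma}\label{lem:sob}
Let $Q$ be a dyadic cube with $7Q\subset\Omega^\eps$, and let $K\ge2$ be a power of $2$. Then
\[
I(5Q)^p\le C\sum_{Q'}I(3Q')^p ,
\]
where $Q'$ runs over the dyadic cubes of side $\ell_Q/K$ in $5Q$, and $C$ is independent of $K$.
\end{lemma}

\begin{proof}
Let $f$ be a real function on the grid graph $\{1,\dots,5K\}^n$, with median $0$. Let $A_t:=\{f>t\}$, and let $\partial A_t$ be the set of edges with exactly one endpoint in $A_t$. For $t>0$ the relative isoperimetric inequality in a cube gives $(\#A_t)^p\le C\#\partial A_t$. We apply Minkowski's inequality with exponent $q>1$, and then its reverse form with exponent $pq<1$:
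\[
\|f_+\|_{q}\le\int_0^\infty(\#A_t)^{1/q}\di t\le C\int_0^\infty\|\chi_{\partial A_t}\|_{pq}\di t\le C\Big\|\int_0^\infty\chi_{\partial A_t}\di t\Big\|_{pq}.
\]
On an edge $\{i,i'\}$ the last integral is at most $|f_i-f_{i'}|$. The same applies to $f_-$. Arguing by components, for every $\R^N$-valued $f$ we find $z\in\R^N$ with
\begin{equation}\label{eq:dsob}
\Big(\sum_i|f_i-z|^q\Big)^p\le C\sum_{i\sim i'}|f_i-f_{i'}|^{pq}.
\end{equation}
If $f$ takes values in $\M$, we may replace $z$ by a nearest point of $\M$.

Now let $f_{Q'}$ be a minimizer for $I(3Q')$. For adjacent cubes we have
$|Q'|\,|f_{Q'}-f_{Q''}|^q\le C(I(3Q')+I(3Q''))$. Moreover
\[
I(5Q)\le C\sum_{Q'}\big(I(3Q')+|Q'|\,|f_{Q'}-z|^q\big).
\]
The assertion follows from \eqref{eq:dsob} and the subadditivity of $t\mapsto t^p$.
\end{proof}

\begin{proposition}\label{prop:count}
Let $U\subset\Omega^\eps$ be open, and let $\mathcal D$ be the family of all defective cubes $Q$ with $20Q\subset U$. Then
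\[
\sum_{Q\in\mathcal D}\ell_Q^{\,n-2}\le\frac C{\eps^2}\int_Ue^2\di x .
\]
\end{proposition}

\begin{proof}
The family $\mathcal D$ is finite. Let $K\ge2$ be a power of $2$, chosen below. For $Q\in\mathcal D$ we write $P\prec Q$ if $P$ is defective, $P\subset7Q$ and $\ell_P\le\ell_Q/K$. In this case $20P\subset20Q$, so $P\in\mathcal D$. We claim that
\begin{equation}\label{eq:rec}
I(5Q)^p\le C_K\Big(\int_{7Q}e^q\di x\Big)^p+C\sum_{P\prec Q}I(5P)^p ,
\end{equation}
where only $C_K$ depends on $K$.

Suppose first that $\ell_Q\le K\eps$. If $v>0$ on $5Q$, then \eqref{eq:FJM}, applied to a branch of $\hat y$, and \eqref{eq:comp} give $I(5Q)\le C\int_{5Q}e^q$. Otherwise $e\ge1-v\ge1/2$ on a ball of radius $\ell_Q/(2K)$ contained in $7Q$. Then $I(5Q)\le C\ell_Q^n\le C_K\int_{7Q}e^q$.

Suppose now that $\ell_Q>K\eps$, and apply Lemma~\ref{lem:sob}. If $Q'$ is defective, then $Q'\prec Q$ and $I(3Q')\le I(5Q')$. If it is not, we use Lemma~\ref{lem:lift}\,iii). Each $P\in\Pf(Q')$ satisfies $P\prec Q$, and belongs to at most $5^n$ of the families $\Pf(Q')$. By subadditivity of $t\mapsto t^p$ we get \eqref{eq:rec}.

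Set $X(Q):=\ell_Q^{\,n-2}a(Q)^p$ and $b(Q):=\eps^{-q}\ell_Q^{\,q-n}\int_{7Q}e^q$. Since $(n-q)p=n-2+\kappa$, we have $I(5Q)^p=\eps^{pq}\ell_Q^\kappa X(Q)$. Hence \eqref{eq:rec} reads
\[
X(Q)\le C_K\ell_Q^{\,n-2}b(Q)^p+C\sum_{P\prec Q}\Big(\frac{\ell_P}{\ell_Q}\Big)^\kappa X(P).
\]
For $\lambda>0$ let $b_\lambda(Q)$ be the contribution of the set $\{e>\lambda\eps/\ell_Q\}$ to $b(Q)$. Then
\[
b(Q)^p\le(7^n\lambda^q)^p+\lambda^p+\lambda^{p-1}b_\lambda(Q).
\]
We choose $\lambda=\lambda(K)$ so that $C_K\big((7^n\lambda^q)^p+\lambda^p\big)\le\eta^p/2$. As $X(Q)\ge\eta^p\ell_Q^{\,n-2}$, the first two terms can be absorbed on the left. With new constants,
\[
X(Q)\le C_K\,\eps^{-q}\ell_Q^{\,q-2}\int_{7Q\cap\{e>\lambda\eps/\ell_Q\}}e^q\di x+C\sum_{P\prec Q}\Big(\frac{\ell_P}{\ell_Q}\Big)^\kappa X(P).
\]

We sum over $Q\in\mathcal D$. At each scale the cubes $7Q$ have overlap at most $7^n$. Since $q<2$, the sum of $\ell^{q-2}$ over the dyadic numbers $\ell>\lambda\eps/e(x)$ is at most $C_K(e(x)/\eps)^{2-q}$. Therefore
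\[
\sum_{Q\in\mathcal D}X(Q)\le\frac{C_K}{\eps^2}\int_Ue^2\di x+CK^{-\kappa}\sum_{P\in\mathcal D}X(P).
\]
It remains to fix $K$ with $CK^{-\kappa}\le1/2$.
\end{proof}

For the rest of this section we consider a sequence of configurations with $F_\eps$ bounded. Passing to a subsequence, the measures $F_\eps(y_\eps,S^\eps;\cdot)$ converge weakly$^*$ in $\Omega$ to a finite measure $\mu$. We often omit the index $\eps$.

Fix open sets $U'\Subset U\Subset\Omega$. Let $\ell_0$ be the dyadic number in $[\eps^{1/4},2\eps^{1/4})$, and let $V$ be the union of the dyadic cubes of side $\ell_0$ which meet $U'$. Let $\Fam$ consist of these cubes, together with all smaller dyadic cubes $P\subset V$ such that $P\subset3Q$ for some defective $Q$ of side $2\ell_P$. For $x\in V$ let $P(x)$ be the smallest cube of the finite family $\Fam$ which contains $x$, and set
\[
g(x):=z_{P(x)}\in\M,\qquad\Sigma_\eps:=\eps\sum_{P\in\Fam}\ell_P^{\,n-2}.
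\]

\begin{lemma}\label{lem:g}
For $\eps$ small the following hold:
\begin{itemize}
\item[i)] if $x\in V\cap3Q$ and $\ell_Q\le\ell_{P(x)}$, then the dyadic cube $Q$ is not defective, and $|z_Q-g(x)|\le C\eps/\ell_Q$;
\item[ii)] $|Dg|(U')\le C\Sigma_\eps$ and $\int_{U'}|w-g|\di x\le C\ell_0\Sigma_\eps$.
\end{itemize}
Moreover $\limsup_\eps\Sigma_\eps\le C\mu(\overline U)$.
\end{lemma}

\begin{proof}
The cubes of side $\ell_0$ contribute at most $\eps\ell_0^{-2}|U|\to0$ to $\Sigma_\eps$. So the last assertion follows from Proposition~\ref{prop:count} and \eqref{eq:reg}.

If $Q$ in i) were defective, the cube of side $\ell_Q/2$ containing $x$ would belong to $\Fam$, against the minimality of $P(x)$. Next, let $Q_1,Q_2$ be non-defective, with $Q_2$ either a neighbor of $Q_1$ of the same size or its parent. Integrating over $Q_1$ gives $|z_{Q_1}-z_{Q_2}|\le C\eps/\ell_{Q_1}$. We pass from $Q$ to the cube of the same size containing $x$, and then through its ancestors up to $P(x)$. None of these cubes is defective, and summing a geometric series proves i).

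The function $g$ is constant on the cubes of a fine dyadic grid. Let $x,x'$ lie in two adjacent cubes of this grid, with $P(x)\neq P(x')$ and $\ell_{P(x)}\le\ell_{P(x')}$. Then $x'\in3P(x)\setminus P(x)$. So the common face lies in $\partial P(x)$, and $|g(x)-g(x')|\le C\eps/\ell_{P(x)}$ by i). This proves the first bound in ii).

Finally, each cube $P=P(x)$ is not defective, and hence $\int_P|w-z_P|\le C\eps\ell_P^{\,n-1}$. Summing over these cubes gives the second bound.
\end{proof}

By compactness in $\BV$ and a diagonal argument, a further subsequence satisfies
\begin{equation}\label{eq:BV}
\beta_\eps\to u,\qquad u\in\BV(\Omega;\M),\qquad|Du|\le C\mu .
\end{equation}

We now improve the last inequality by a logarithm. For $R_0\in\SO$ we choose a map $\tau=\tau_{R_0}\in C_c^\infty(\R^N;\R^{n\times n})$ with
\begin{equation}\label{eq:tau}
\tau(t\,j(F))=F\qquad\text{for }t\in[\tfrac12,1],\ F\in\Nb\cap\overline B_{r_0}(R_0).
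\end{equation}
This is possible because, by \eqref{eq:r0}, $(t,F)\mapsto t\,j(F)$ is an embedding near this compact set.

\begin{proposition}\label{prop:log}
There is $\sigma_0\in(0,1/2)$ with the following property. Let $u,\mu$ be as in \eqref{eq:BV}. Let $\overline B_{2r}(x_0)\subset\Omega$, $R_0\in\SO$ and $\sigma\in(0,\sigma_0]$ satisfy
\[
\mu(\overline B_{2r}(x_0))\le\sigma r^{n-1},\qquad\fint_{B_r(x_0)}|u-j(R_0)|\di x\le\sigma_0 .
\]
Then for every $\zeta\in C_c^1(B_r(x_0))$ with $|\zeta|+r|\nabla\zeta|\le1$
\begin{equation}\label{eq:log}
\Big|\int\zeta\di\Curl\tau(u)\Big|\le C\frac{\sigma}{|\log\sigma|}\,r^{n-1}.
\end{equation}
The constant $C$, but not $\sigma_0$, depends also on the Lipschitz constant of $\tau$.
\end{proposition}

\begin{proof}
Replacing $y$ by $y(x_0+r\,\cdot)/r$ and $\eps$ by $\eps/r$, we may assume $x_0=0$ and $r=1$. We use Lemma~\ref{lem:g} with $U'=B_{3/2}$ and $U=B_2$, so that $\Sigma_\eps\le C\sigma$ for $\eps$ small. By the Sobolev--Poincar\'e inequality there is $z=z_\eps\in\M$ with
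\begin{equation}\label{eq:z}
\|g-z\|_{L^{n/(n-1)}(B_{3/2})}\le C\sigma,\qquad\text{and hence}\qquad|z-j(R_0)|\le C\sigma_0 .
\end{equation}
Let $f:=|g-z|$.

\emph{Step 1. Choice of a scale.}
For a dyadic number $\ell$ put $s:=\eps/\ell$ and
\[
D_\ell:=\int_s^{2s}\Per(\{f>t\};B_{3/2})\di t+\frac\eps\ell\sum_{P\in\Fam,\ \ell_P<\ell}\ell_P^{\,n-1}.
\]
By the coarea formula, $\sum_\ell D_\ell\le|Dg|(B_{3/2})+\Sigma_\eps\le C\sigma$. If $\sigma_0$ is small, at least $c|\log\sigma|$ values of $\ell$ satisfy $\sigma^{1/2}\le s\le\sigma^{1/4}$. We fix one of them for which
\begin{equation}\label{eq:Dl}
D_\ell\le C\sigma/|\log\sigma| .
\end{equation}
For $\eps$ small we have $\eps\le\ell\le\eps\sigma^{-1/2}<\ell_0$. We also fix $t\in(s,2s)$ such that $s\Per(\{f>t\};B_{3/2})\le D_\ell$.

\emph{Step 2. The exceptional set.}
Consider the dyadic cubes $Q$ of side $\ell$ which meet $B_1$. We say that $Q$ is of type I if at least a quarter of it is covered by cubes of $\Fam$ of side less than $\ell$. We say that it is of type II if $|Q\cap\{f>t\}|\ge|Q|/2$. Let $Y$ be the union of the cubes of either type.

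The number $k$ of cubes of type I satisfies $k\ell^n\le4\sum_{\ell_P<\ell}\ell_P^n$, whence $sk\ell^{n-1}\le4D_\ell$. If a cube of type II is adjacent to one which is not of type II, then $\{f>t\}$ has density between $1/4$ and $3/4$ in their union. Its perimeter in the union is thus at least $c\ell^{n-1}$. Therefore
\begin{equation}\label{eq:Y}
s\Per(Y;B_1)\le CD_\ell,\qquad|Y|\le k\ell^n+2|\{f>s\}\cap B_{3/2}|\le C\sigma/s\le C\sigma^{1/2}.
\end{equation}

\emph{Step 3. Estimates outside $Y$.}
Let $T:=(\tau(w)-\tau(z))*\phi_\ell$, and let $Q$ be of neither type. Then $Q$ contains a point $x$ with $f(x)\le t$ and $\ell_{P(x)}\ge\ell$. By Lemma~\ref{lem:g}\,i), $Q$ is not defective and $|z_Q-z|\le Cs$. Consequently
\begin{equation}\label{eq:Ts}
|T|\le C\fint_{3Q}|w-z|\di x\le Cs\qquad\text{on }\overline Q .
\end{equation}
If $\sigma_0$ is small, \eqref{eq:z} shows that $z_Q=j(R)$ for some $R\in\SO$ with $|R-R_0|\le r_0/2$. We apply Lemma~\ref{lem:lift} with this $R$. By \eqref{eq:tau}, $\tau(w)=\nabla\tilde y$ almost everywhere in $3Q\setminus O$. In $O$ we have $|\tau(w)-\nabla\tilde y|\le C|w-z_Q|+|R-\nabla\tilde y|$. Since $\nabla\tilde y$ is curl-free,
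\[
\int_Q|\Curl T|\di x\le\frac C\ell\int_{3Q}|\tau(w)-\nabla\tilde y|\di x\le\frac{C\eps}\ell\sum_{P\in\Pf(Q)}\ell_P^{\,n-1}.
\]
Each $P$ occurs for at most $5^n$ cubes $Q$. It is defective and has side at most $\ell$, so its children belong to $\Fam$ and have side less than $\ell$. Summing over $Q$ we find
\begin{equation}\label{eq:curlT}
\int_{B_1\setminus Y}|\Curl T|\di x\le CD_\ell .
\end{equation}

\emph{Step 4. Conclusion.}
We write $T\wedge\nabla\zeta$ for the tensor with entries $T_{il}\partial_k\zeta-T_{ik}\partial_l\zeta$. Integrating by parts in $B_1\setminus Y$ and using \eqref{eq:Y}--\eqref{eq:curlT}, we get
\[
\Big|\int_{B_1\setminus Y}T\wedge\nabla\zeta\di x\Big|\le\int_{B_1\setminus Y}|\Curl T|\di x+Cs\Per(Y;B_1)\le CD_\ell .
\]
By H\"older's inequality, \eqref{eq:z} and \eqref{eq:Y},
\[
\int_{B_1\cap Y}|T|\di x\le C\int_{B_{3/2}}|w-g|\di x+C\sigma|Y|^{1/n}\le o(1)+C\sigma^{1+1/(2n)}.
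\]
As $\eps\to0$ we have $\ell\to0$, so $T+\tau(z)\to\tau(u)$ in $L^1(B_1)$. Constants do not contribute to $\int T\wedge\nabla\zeta$. Thus \eqref{eq:log} follows from \eqref{eq:Dl}.
\end{proof}

We fix a finite set $\mathcal R\subset\SO$ such that every point of $\M$ is at distance less than $\sigma_0/2$ from $j(\mathcal R)$. We use the proposition only with $R_0\in\mathcal R$, so that $C$ is uniform. We may also assume $\sigma_0$ so small that $\M\cap B_{\sigma_0}(j(R_0))\subset j(\SO\cap B_{r_0}(R_0))$ for all $R_0\in\SO$.

\begin{theorem}\label{thm:comp}
The map $u$ in \eqref{eq:BV} belongs to $\PC(\Omega;\M)$. Thus {\rm(C)} holds.
\end{theorem}

\begin{proof}
Let $\lambda$ be the total variation of the diffuse part of $Du$, and suppose that $\lambda\ne0$. At $\lambda$-almost every point $x_0$ the following properties hold; all balls are centered at $x_0$.
\begin{itemize}
\item[a)] The map $u$ has an approximate limit at $x_0$, and $\sigma_r:=r^{1-n}\mu(\overline B_{2r})\to0$. Indeed, both properties can fail only on a set which is $\sigma$-finite for $\Hn$, and $\lambda$ vanishes on such sets.
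\item[b)] The ratio $\mu(B_r)/\lambda(B_r)$ has a finite limit. For every $R_0\in\mathcal R$ there is a tensor $M$ with $|D\tau_{R_0}(u)-M\lambda|(B_r)=o(\lambda(B_r))$. This is Besicovitch's differentiation theorem.
\item[c)] There are radii $r\to0$ with $\lambda(B_{3r})\le6^{n+1}\lambda(B_{r/2})$. Otherwise $\lambda(B_r)=o(r^n)$, which happens only on a $\lambda$-null set.
\end{itemize}

Choose $R_0\in\mathcal R$ with $j(R_0)$ at distance less than $\sigma_0/2$ from the approximate limit. Near this limit, $\tau=\tau_{R_0}$ restricts to a diffeomorphism of $\M$ onto an open subset of $\SO$. By the chain rule in $\BV$, for $\lambda$-almost every $x_0$ we have $M\ne0$, and the component of $M$ in each direction $k$ has the form $R\,\Xi^k$. Here $R\in\SO$ does not depend on $k$ and $\Xi^k$ is skew-symmetric.

A tensor $\Xi^k_{il}$ which is skew in $(i,l)$ and symmetric in $(l,k)$ is zero. Hence the density of $\Curl\tau(u)$ with respect to $\lambda$ does not vanish at $x_0$.

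Take $\zeta\ge0$ as in Proposition~\ref{prop:log}, with $\zeta\ge c$ on $B_{r/2}$. Along the radii in c), the left-hand side of \eqref{eq:log} is at least $c(x_0)\lambda(B_{r/2})$ for $r$ small. By a), b) and c), the right-hand side with $\sigma=\sigma_r$ is
\[
C\mu(\overline B_{2r})/|\log\sigma_r|=o(\lambda(B_{r/2})).
\]
This is a contradiction.
\end{proof}

\section{The surface energy density}\label{sec:psi}

For $R^\pm\in\SO$ and a unit vector $\nu$, let $u_0:=R^\pm$ on $\{\pm x\cdot\nu>0\}$. We define
\begin{equation}\label{eq:psi}
\psi(R^-,R^+,\nu):=\inf\Big\{\liminf_{k\to\infty}F_{\eps_k}(y_k,S^k;Q^\nu)\colon\eps_k\to0,\ \beta_k\to u_0\text{ in }Q^\nu\Big\}.
\end{equation}
The infimum is taken also over the open unit cubes $Q^\nu$ centered at $0$ with a face orthogonal to $\nu$. The value depends only on the classes of $R^\pm$ modulo $\G$. From the definition and the invariance of $W$ we get, for $O\in\SO$,
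\begin{equation}\label{eq:inv}
\psi(R^-,R^+,\nu)=\psi(R^+,R^-,-\nu)=\psi(R^-O,R^+O,O^T\nu).
\end{equation}
In the proofs of this section we may therefore assume $x\cdot\nu=x_n$.

\begin{proposition}\label{prop:RS}
The bounds \eqref{eq:RS} hold.
\end{proposition}

\begin{proof}
We choose the representatives so that $|R^+-R^-|=\theta$, and we may assume $\theta>0$.

\emph{Lower bound.}
Take a competitor in \eqref{eq:psi} whose energies converge to $m<\infty$. By \eqref{eq:BV}, $\theta\le Cm$. Since $\varrho(\theta)\le C$, it suffices to treat the case in which $m$, and hence $\theta$, is small.

Then $j(R^-)$ and $j(R^+)$ lie in $B_{\sigma_0}(j(R_0))$ for some $R_0\in\mathcal R$. By \eqref{eq:r0} and \eqref{eq:tau}, the two values of $\tau(u_0)$ are rotations at distance $\theta$. The nonzero singular values of a difference of two rotations have even multiplicity. So the restriction of this difference to $\nu^\perp$ has norm at least $c\theta$. Thus $\Curl\tau(u_0)$ has a constant density of norm at least $c\theta$ on $\{x_n=0\}$.

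Proposition~\ref{prop:log}, with $r=1/5$ and $\sigma=5^{n-1}m$, gives $\theta\le C\sigma/|\log\sigma|$. If $\sigma\ge\theta^{1/2}$, then $\sigma\ge c\varrho(\theta)$. Otherwise $|\log\sigma|\ge\frac12|\log\theta|$, and again $\sigma\ge c\varrho(\theta)$.

\emph{Upper bound.}
We use $n$ arrays of dislocations of the kind considered in \cite{RS}. Write
\[
R^+-R^-=\sum_kb_k\otimes(\xi_k+\alpha_k\nu),\qquad\xi_k\perp\nu,\quad|\xi_k|\le C\theta .
\]
If $\xi_k=0$, let $\varphi_k:=0$ and $Z_k:=\emptyset$. Otherwise let $t_k:=\eps/|\xi_k|$, let $\chi(t):=0\vee(t+\frac12)\wedge1$, and set
\[
\Phi_k(x):=1-\chi(x_n/t_k)+\chi(x_n/t_k)\exp(2\pi i\,\xi_k\cdot x/\eps).
\]
The zero set of $\Phi_k$ is $Z_k:=\{x_n=0,\ \xi_k\cdot x\in\eps(\Z+\frac12)\}$. Outside $Z_k$ we define $\varphi_k$, modulo $\eps\Z$, by $\Phi_k=|\Phi_k|\exp(2\pi i\varphi_k/\eps)$.

For $|x_n|>t_k/2$ we have $\nabla\varphi_k=\xi_k\chi_{\{x_n>0\}}$. For $|x_n|<t_k/2$ we have $\dist(x,Z_k)\le t_k$ and $|\Phi_k|\ge c\dist(x,Z_k)/t_k$. Hence
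\[
|\nabla\varphi_k-\xi_k\chi_{\{x_n>0\}}|\le C\eps/\dist(x,Z_k)\qquad\text{for }|x_n|<t_k/2 .
\]
We take $S:=\bigcup_kZ_k$ and $y:=R^-x+\sum_k(\alpha_k(x_n)_++\varphi_k)b_k$. This is an $\eps$-configuration, and outside the core
\[
|\beta-u_0|\le C\sum_k|\nabla\varphi_k-\xi_k\chi_{\{x_n>0\}}|.
\]
For $\eps$ small, at most $C/t_k$ components of $Z_k$ are relevant in the unit cube. Each contributes at most $C\eps^2\log(2+t_k/\eps)$ to $\int|\beta-u_0|^2+|S_\eps|$. Hence $\beta\to u_0$, and $F_\eps\le C\sum_k\varrho(|\xi_k|)\le C\varrho(\theta)$.
\end{proof}

Next we show that $\psi$ is almost attained, for every $\eps$, by a thin layer between two undeformed crystals.

\begin{lemma}\label{lem:layer}
Let $R^\pm\in\SO$, $\Pi=\{(x-x_0)\cdot\nu=0\}$ and $\delta\in(0,1/2)$. There are $L>0$ and $\eps$-configurations in $\R^n$ which, in $\{\pm(x-x_0)\cdot\nu>L\eps\}$, have no core and have $R^\pm x$ as a branch, and which satisfy
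\[
\limsup_{\eps\to0}F_\eps(y_\eps,S^\eps;A)\le\big(\psi(R^-,R^+,\nu)+C\delta\big)\Hn(\Pi\cap\overline A)
\]
for every bounded open set $A$.
\end{lemma}

\begin{proof}
\emph{Step 1. Lifting along a slab.}
Take a competitor in \eqref{eq:psi}, on $Q^\nu=Q'\times(-\frac12,\frac12)$, whose energies are at most $\psi+\delta$. We omit the index $k$. Fix $\Lambda\ge2$, and let $\ell$ be the inverse of an integer with $\Lambda\eps\le\ell\le2\Lambda\eps$.

The function $f:=\dG^2(\beta,u_0)+\chi_{S_\eps}$ tends to zero in $L^1(Q^\nu)$. By averaging we find $t\in(\delta/4,\delta/2)$ and positive numbers $\omega\to0$ with
\[
\int_{Q'\times(t-2\ell,t+3\ell)}f\di x\le\omega^2\ell .
\]
We divide the slab $Q'\times(t,t+\ell)$ into cubes $P$ of side $\ell$. We discard those with $5P\not\subset\overline{Q^\nu}$ or $\int_{5P}f>\omega\ell^n$. Their number is $o(\ell^{1-n})$.

For the remaining cubes we eventually have $|S_\eps\cap5P|<|B_\eps|$, so that $3P$ misses the core. By \eqref{eq:FJM} and Poincar\'e's inequality there are a branch $y_P$ on $3P$ and a vector $c_P$ with
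\begin{equation}\label{eq:yP}
\fint_{3P}\big(|\nabla y_P-R^+|^2+\ell^{-2}|y_P-R^+x-c_P|^2\big)\di x\le C\omega .
\end{equation}

Let $D$ be the half-open cell spanned by $b_1,\dots,b_n$, and let $a\in D$. Translating $y_P$ and $c_P$ by an element of $\eps\Lat$, we achieve $c_P\in\eps(a+D)$. We also discard the cubes for which $c_P$ is within $\omega^{1/4}\eps$ of the boundary of this cell. By averaging over $a$ we can arrange that their number is $o(\ell^{1-n})$.

Let $P,P'$ be retained cubes such that the interiors of $3P$ and $3P'$ meet. The overlap contains a cube of side $\ell$. By \eqref{eq:yP} and \eqref{eq:r0}, for $\omega$ small the transition from $y_{P'}$ to $y_P$ is a translation by some $\eps b\in\eps\Lat$, and
\[
|c_P-c_{P'}-\eps b|\le C\Lambda\omega^{1/2}\eps .
\]
This forces $b=0$. So the maps $y_P$ define a single branch $\bar y$ on a neighborhood of the retained cubes.

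\emph{Step 2. Affine boundary values.}
We keep $y$ below the slab and use $R^+x$ above it. On the retained cubes we use $(1-\chi)\bar y+\chi R^+x$, with $\chi:=(x_n-t)/\ell$. We replace $S$ by the union of $S\cap\{x_n\le t+\eps\}$ and of the closures of the discarded cubes. The volume of the core grows by at most $o(\ell)$. By \eqref{eq:yP} and $|c_P|\le C\eps$, the elastic energy in the slab is at most $C(\omega+\Lambda^{-2})\ell$.

We do the same for $x_n<0$, and we take $\Lambda=1/\delta$. For some $\bar\eps\le\delta^2$ we obtain an $\bar\eps$-configuration $(y^*,S^*)$ on $Q'\times\R$ with $F_{\bar\eps}\le\psi+C\delta$. In $\{\pm x_n>\delta\}$ it has no core and has the branch $R^\pm x$. We may assume $S^*\subset(Q'\times\R)_{\bar\eps}$.

\emph{Step 3. Tiling.}
Given $\eps$, put $h:=\eps/\bar\eps$ and tile $\Pi$ by cubes $z+hQ'$. On the cylinder over each of them we use $h\,y^*((x-z)/h)$ and the set $z+hS^*$. Let $s:=(x-x_0)\cdot\nu$. For $\pm s>\delta h$ this deformation has the branch $R^\pm(x-z)$, and hence also a branch $R^\pm x+c_z^\pm$ with $|c_z^\pm|\le C\eps$. There we replace it by
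\[
R^\pm x+\big(2-|s|/(\delta h)\big)_+c_z^\pm .
\]
Finally we add to $S$ the lateral boundaries of the cylinders, for $|s|\le2\delta h$.

The result is an $\eps$-configuration of the required form. Per unit area of $\Pi$, the correction of the constants increases $F_\eps$ by at most $C\eps/(\delta h)\le C\delta$. The additional core lies within distance $2\eps$ of the added walls, and it also costs at most $C\delta$. Since $h\to0$, the estimate follows.
\end{proof}

\begin{proposition}\label{prop:cont}
The function $\psi$ is continuous. Thus {\rm(RS)} holds.
\end{proposition}

\begin{proof}
We use Lemma~\ref{lem:layer} on two parallel hyperplanes, and let their distance and $\delta$ tend to zero after $\eps$. A diagonal argument gives
\[
\psi(R^-,R^+,\nu)\le\psi(R^-,R,\nu)+\psi(R,R^+,\nu)\qquad\text{for all }R\in\SO .
\]
Together with the upper bound in \eqref{eq:RS}, this shows that $\psi$ is continuous in $(R^-,R^+)$, uniformly in $\nu$. Continuity in $\nu$ then follows from \eqref{eq:inv}.
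\end{proof}

\section{Proof of $\Gamma$-convergence}\label{sec:gamma}

\subsection{Lower bound}
The lower bound follows from the definition of $\psi$ by the blow-up method.

\begin{proof}[Proof of {\rm(LB)}]
We may assume that the energies converge to a finite limit and that the energy measures converge weakly$^*$ to $\mu$. Up to an $\Hn$-null set, $J_u$ is a disjoint union of countably many Borel subsets of $C^1$ hypersurfaces. We differentiate $\mu$ with respect to the area measure of each hypersurface. For $\Hn$-almost every $x_0\in J_u$, with $\nu=\nu_u(x_0)$, the limit
\[
m(x_0):=\lim_{r\to0}r^{1-n}\mu\big(x_0+r\overline{Q^\nu}\big)
\]
exists, and $\int_{J_u}m\di\Hn\le\mu(\Omega)$. Moreover $u(x_0+r\,\cdot)$ converges in $L^1(Q^\nu)$ to the pure jump between $u^-(x_0)$ and $u^+(x_0)$.

The pair $\big(y_\eps(x_0+r\,\cdot)/r,\,(S^\eps-x_0)/r\big)$ is an $(\eps/r)$-configuration. Its energy $F_{\eps/r}$ in $Q^\nu$ equals $r^{1-n}F_\eps(y_\eps,S^\eps;x_0+rQ^\nu)$. A diagonal choice of $r\to0$ and $\eps/r\to0$ gives a competitor in \eqref{eq:psi}. Hence $m\ge\psi(u^-,u^+,\nu_u)$ almost everywhere on $J_u$, and
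\[
F(u)\le\mu(\Omega)\le\liminf_{\eps\to0}F_\eps(y_\eps,S^\eps;\Omega).\qedhere
\]
\end{proof}

\subsection{Upper bound}
We use the density theorem of Braides, Conti and Garroni \cite{BCG}. It states that a $\BV$ map $u$ with finitely many values on a bounded Lipschitz domain is the $L^1$ limit of maps $u_k$ with values in the same set and with polyhedral jump sets. Moreover, there are diffeomorphisms $f_k$, tending to the identity in $C^1$, such that $D(u\circ f_k)-Du_k\to0$ in total variation.

\begin{proof}[Proof of {\rm(UB)}]
Assume $F(u)<\infty$. By a diagonal argument it suffices to construct recovery sequences for a class of maps which is dense in energy.

\emph{Step 1. Reduction to finitely many values.}
For $\delta>0$ and $a\in[0,1)^N$ consider the partition of $\R^N$ into cubes with vertices in $\delta(a+\Z^N)$. Let $\pi_a$ send each cube which meets $\M$ to a point of $\M$ in it, chosen measurably in $a$.

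The derivative of $u$ is concentrated on $J_u$. By the coarea formula for the components of $u$, for almost every $a$ the finitely valued map $\pi_a\circ u$ is in $\BV$ and jumps only on $J_u$, up to a null set. By Fubini's theorem, for almost every $a$ its traces there are $\pi_a(u^\pm)$.

Let $t:=|u^+-u^-|$. The two traces lie in different cubes for a set of shifts $a$ of measure at most $Ct/\delta$. By \eqref{eq:RS} and the monotonicity of $\varrho(t)/t$,
\[
\int\psi(\pi_a(u^-),\pi_a(u^+),\nu_u)\di a\le C\min\{1,t/\delta\}\,\varrho(t+C\delta)\le C\varrho(t).
\]
The right-hand side is integrable on $J_u$, again by \eqref{eq:RS}. By Proposition~\ref{prop:cont}, the left-hand side tends to $\psi(u^-,u^+,\nu_u)$ as $\delta\to0$. Dominated convergence provides shifts $a(\delta)$ with $\limsup_{\delta\to0}F(\pi_{a(\delta)}\circ u)\le F(u)$. These maps converge uniformly to $u$.

\emph{Step 2. Reduction to polyhedral partitions.}
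Let $u$ take finitely many values. By a bi-Lipschitz reflection across $\partial\Omega$ we extend it to a Lipschitz neighborhood of $\overline\Omega$, with the same values and with $|Du|(\partial\Omega)=0$. On this neighborhood we apply the result of \cite{BCG}. Since $\psi$ is continuous, the approximating maps satisfy
\[
\limsup_{k\to\infty}\int_{J_{u_k}\cap\overline\Omega}\psi(u_k^-,u_k^+,\nu_{u_k})\di\Hn\le F(u).
\]

\emph{Step 3. Construction.}
Let $u$ be a polyhedral partition of a neighborhood of $\overline\Omega$, and choose a representative $R_i\in\SO$ of each of its values. After subdivision, the jump set consists of finitely many $(n-1)$-dimensional simplices. They meet only along their relative boundaries, and the traces are constant on each. Let $Z$ be the union of these relative boundaries.

Fix $\delta\in(0,1/2)$. Within distance $2L\eps$ of each simplex we use the configuration of Lemma~\ref{lem:layer}, where $L$ is the largest of the finitely many constants involved. In the rest of the $i$-th grain we set $y:=R_ix$. If $L'$ is large enough, independently of $\eps$, the layers are disjoint outside $Z_{L'\eps}$ and match the adjacent grains. We add $Z_{L'\eps}$ to $S$.

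Since $Z$ has dimension $n-2$, this adds a core of volume $O(\eps^2)$. All modifications take place in a set of volume $O(\eps)$, so $\beta_\eps\to u$. Finally,
\[
\limsup_{\eps\to0}F_\eps(y_\eps,S^\eps;\Omega)\le\int_{J_u\cap\overline\Omega}\big(\psi(u^-,u^+,\nu_u)+C\delta\big)\di\Hn .
\]
Letting $\delta\to0$ completes the proof of (UB), and of Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bi}]
The upper bound follows from Lemma~\ref{lem:layer} and \eqref{eq:RS}. For the lower bound, (C) shows that almost minimizers converge along a subsequence to some $u\in\PC(\Omega;\SO/\G)$, with $u=R^\pm$ for $\pm x_n>1/2$.

On almost every vertical line $u$ is a pure jump function, so the sum of $\dG(u^-,u^+)$ over its jumps is at least $\theta$. Since $\varrho$ is increasing and subadditive, the corresponding sum of $\varrho(\dG(u^-,u^+))$ is at least $\varrho(\theta)$. Integrating over $\omega$ and using \eqref{eq:RS}, we get $F(u)\ge c\varrho(\theta)\Hn(\omega)$. We conclude by (LB).
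\end{proof}

\end{document}
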